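\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\CC{\mathbf{C}}
\newcommand\QQ{\mathbf{Q}}
\newcommand\NN{\mathbf{N}}
\newcommand\proj{\mathbf{P}}
\newcommand\symgrp{\mathfrak{S}}
\newcommand\gl{\mathfrak{gl}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cR{\mathcal{R}}
\newcommand\sx{\mathsf{x}}
\newcommand\dbar{\bar\partial}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
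\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\title[Obstructions to mild desingularization]{Polynomial identities and obstructions to mild desingularization of algebraic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, up to a constant factor, how degenerate a map must be allowed to be in order to realize algebraic cycles with rational coefficients. Fix $c\ge2$. The least $s$ such that all cycles of codimension $c$ on all smooth complex projective $n$-folds are rational combinations of images of smooth varieties under morphisms of corank at most $s$ has order $\sqrt n$. The same holds if the sources may be local complete intersections. In topology, embeddings suffice.

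The lower bound comes from a hierarchy of operations on rational Chow groups with values in coherent cohomology. They vanish on maps of small corank because the Atiyah class of the direct image along such a map satisfies the polynomial identities of a Lie superalgebra of vector fields. As a second application, a smooth projective family over a compact locally symmetric variety of type $\SU(k,\ell)$ has finite monodromy unless the dimension of its fibers is at least linear in the real rank.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Steenrod asked which homology classes are images of fundamental classes of manifolds. Thom found obstructions, and proved that they disappear rationally: a nonzero multiple of any class in a closed oriented manifold is represented by an embedded submanifold \cite{Thom}. On algebraic cycles the obstructions to Steenrod's problem vanish, by resolution of singularities \cite{Hir64}. Hu recently explained this vanishing by motivic bidegrees, without resolution \cite{Hu}. Since then Bachmann and Hopkins have determined the motivic Steenrod algebra at the characteristic \cite{BH}, and resolution in all characteristics has been announced \cite{Anon}. These results concern the existence of a desingularization. In this paper we ask how mild a desingularization can be, when the cycle is allowed to move in its class.

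We measure a morphism $f\colon Z\to X$ by its \textit{corank}, the largest dimension of the kernel of $T_zZ\to T_{f(z)}X$. Embeddings and immersions have corank zero. A bound on the corank is a weak restriction. It limits neither the multiplicities of the image nor the number of its branches through a point, and it allows fibers of positive dimension. Let $s(n,c)$ be the least $s$ such that, for every smooth complex projective $n$-fold $X$, the group $\CH^c(X)_\QQ$ is spanned by classes $f_*[Z]$ with $Z$ smooth projective and $f$ of corank at most $s$. Thom's theorem says that the topological counterpart of $s(n,c)$ is zero. We prove (Theorem~\ref{thm:order}) that for $2\le c\le n$,
\[
\frac{\sqrt n-11c-8}{20}<s(n,c)<\sqrt n.
\]
The lower bound also holds modulo homological equivalence and for sources which are only local complete intersections. It is proved on Grassmannians. If $\min(k,\ell)\ge20s+11c+8$, then every $f\colon Z\to\Gr(k,k+\ell)$ of codimension $c$ and corank at most $s$ satisfies
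\[
f_*[Z]\in\QQ\cdot\sigma_1^c,
\]
where $\sigma_1$ is the hyperplane class (Theorem~\ref{thm:main}). On $\Gr(k,2k)$, therefore, maps of corank less than $k$ realize all rational classes, while maps of corank up to about $k/20$ realize only the multiples of the class of a complete intersection.

For embeddings, the problem goes back to Borel and Haefliger \cite[5.17]{BoHa}. Kleiman proved that smooth subvarieties span $\CH^c(X)_\QQ$ when $n\le2c+1$ \cite{Kle}. Koll\'ar and Voisin, extending work of Hironaka \cite{Hir68}, proved that they generate $\CH^c(X)$ when $n<2c$ \cite{KV}. The counterexamples of Hartshorne, Rees and Thomas \cite{HRT} and their successors \cite{Deb,BD,Ben} concern integral coefficients, and the rational question for $n\ge2c+2$ is recorded as open in \cite{KV}. The case $s=0$ of our theorem answers it negatively, as the analogy with Hartshorne's conjecture \cite{Har} suggests. Our concern is the whole hierarchy $s\ge0$. Its topological model is the work of Grant and Sz\H{u}cs \cite{GS}, who showed that neither immersions nor maps with finitely many multisingularity types realize all mod $2$ homology classes.

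Since topological obstructions are torsion, a different kind of operation is needed. The Atiyah class makes every perfect complex on $X$ a representation of the Lie algebra $T_X[-1]$ \cite{Kap}, and the traces of its iterates are the big Chern classes in $H^r(X,\Omega_X^{\otimes r})$ studied in \cite{Kap,Ram}. Our main observation is that when $f$ has codimension $c$ and corank at most $s$, this action on $Rf_*\cO_Z$ can be represented by vector fields in $s$ even and $s+c$ odd variables. It therefore satisfies all the polynomial identities of such vector fields (Theorem~\ref{thm:PI}). Locally on $Z$ this is to be expected, because $Z$ is cut out of $X\times\CC^s$ by $s+c$ equations. The work lies in making it hold globally, at the level of cochains, without increasing the number of variables.

Lie algebras of vector fields are well known to satisfy identities; see \cite{Raz}. A dimension count in the style of Regev \cite{Reg} produces one whose degree is quadratic in the number of variables, and which fails for the curvature of a Grassmannian whose size is linear in that number. Taking traces, we get an additive operation
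\[
\ob_{s,c}\colon\CH^c(X)_\QQ\longrightarrow H^r(X,\Omega_X^{\otimes r}),\qquad r=8(2s+c+1)^2+c-2,
\]
which commutes with pullback and kills the classes of maps of corank at most $s$. It plays the part of Thom's Steenrod operations.

The same identities constrain smooth families. We show that a smooth projective family of $s$-folds, $s\ge2$, over a compact quotient of the symmetric domain of $\SU(k,\ell)$ has finite monodromy once $\min(k,\ell)\ge10s+9$ (Theorem~\ref{thm:families}). For families of curves, finiteness follows from the rigidity theorem of Farb and Masur \cite{FM}. The linear order of the bound is again optimal. We do not determine the best constants in either application, and our methods do not address positive characteristic.

Section~\ref{sec:PI} constructs the polynomial identities. Section~\ref{sec:atiyah} proves that Atiyah classes of direct images satisfy them. Section~\ref{sec:obstructions} defines the obstructions, computes them on Grassmannians and bounds $s(n,c)$. Section~\ref{sec:families} treats families over locally symmetric varieties.

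\section{Polynomial identities}\label{sec:PI}
In this section we find a Lie polynomial which vanishes on vector fields in few variables but not on the curvature of a large Grassmannian. We bound the number of conditions imposed by the first requirement, and then the dimension of the space of polynomials violating the second.

Let $\Lie(m)$ be the space of multilinear Lie polynomials in the free associative algebra $\QQ\langle\sx_1,\dots,\sx_m\rangle$. It has dimension $(m-1)!$. For a multilinear polynomial $u=\sum_{\sigma\in\symgrp_m}u_\sigma\sx_{\sigma(1)}\cdots\sx_{\sigma(m)}$ and odd elements $a_1,\dots,a_m$ of an associative superalgebra, put
\[
u\langle a_1,\dots,a_m\rangle=\sum_\sigma\sgn(\sigma)\,u_\sigma\,a_{\sigma(1)}\cdots a_{\sigma(m)}.
\]
If $\vartheta_1,\dots,\vartheta_m$ are auxiliary Grassmann variables, then
\begin{equation}\label{eq:grassmann}
u(\vartheta_1a_1,\dots,\vartheta_ma_m)=\pm\,\vartheta_1\cdots\vartheta_m\,u\langle a_1,\dots,a_m\rangle.
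\end{equation}
In particular, for $w\in\Lie(m)$ the expression $w\langle a_1,\dots,a_m\rangle$ is a universal linear combination of iterated supercommutators. All brackets below are supercommutators, and $e$ denotes the base of natural logarithms.

\subsection{Identities of vector fields}
\begin{definition}
Let $R$ be a supercommutative $\CC$-algebra. An \textit{$(s|t)$-system} on $R$ is a family of derivations $\nu_1,\dots,\nu_{s+t}$, of which $s$ are even and $t$ are odd, such that $[\nu_i,\nu_j]=0$ for all $i,j$. Some $\nu_i$ may be zero. We call $w\in\Lie(m)$ an \textit{$(s|t)$-identity} if
\[
w\langle\xi_1,\dots,\xi_m\rangle=0
\]
for every $R$, every $(s|t)$-system on $R$, and all odd derivations $\xi_j\in\sum_iR\,\nu_i$.
\end{definition}

\begin{lemma}\label{lem:count-identities}
Let $N=s+t\ge1$. The $(s|t)$-identities form a subspace of $\Lie(m)$ of codimension at most $(eN(N+1))^m$.
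\end{lemma}
\begin{proof}
By \eqref{eq:grassmann} it suffices to make $w(\xi_1,\dots,\xi_m)$ vanish for even derivations $\xi_j=\sum_ig_{ji}\nu_i$. If $g\nu_i$ and $g'\nu_{i'}$ are even, then
\[
[g\nu_i,g'\nu_{i'}]=g\,\nu_i(g')\,\nu_{i'}-g'\,\nu_{i'}(g)\,\nu_i.
\]
Repeated use of this formula and of the Leibniz rule gives an expansion
\[
w(\xi_1,\dots,\xi_m)=\sum L_{\mathbf a,\mathbf i}(w)\,(\nu^{a_1}g_{1i_1})\cdots(\nu^{a_m}g_{mi_m})\,\nu_{i_0}.
\]
The sum runs over $\mathbf i=(i_1,\dots,i_m)\in\{1,\dots,N\}^m$ and over tuples $\mathbf a$ of multi-indices $a_j\in\NN^N$ with $\sum_j|a_j|=m-1$. The index $i_0$ is determined by $(\mathbf a,\mathbf i)$, because the $m$ derivations occurring in a term are $\nu_{i_1},\dots,\nu_{i_m}$ in some order. The $L_{\mathbf a,\mathbf i}$ are rational linear forms on $\Lie(m)$, independent of $R$, of the system and of the $g_{ji}$. Their common kernel consists of identities, and their number is at most
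\[
N^m\binom{mN+m-2}{m-1}\le N^m\binom{m(N+1)}{m}\le(eN(N+1))^m.\qedhere
\]
\end{proof}

\subsection{Curvature matrices}
Given $k,\ell\ge1$, take Grassmann variables $\zeta_{i\beta}$ with $1\le i\le k$ and $1\le\beta\le\ell$. Let $E_{ij}$ be the matrix units of $\gl_k$. For $v=(j,\beta)$ define the odd matrix
\begin{equation}\label{eq:theta}
\Theta_v=\sum_{i=1}^kE_{ij}\,\zeta_{i\beta}.
\end{equation}
These will be the components of the curvature of the tautological bundle on a Grassmannian.

\begin{definition}
A polynomial $w\in\Lie(m)$ \textit{survives in size $h$} if, for $k=\ell=h$, there are $v_1,\dots,v_m$ with $w\langle\Theta_{v_1},\dots,\Theta_{v_m}\rangle\ne0$.
\end{definition}

The same expression is then nonzero for all $k,\ell\ge h$, as one sees by setting the additional variables equal to zero.

\begin{lemma}\label{lem:count-survival}
Put $d=m+1$ and $q=h+1$. The elements of $\Lie(m)$ which do not survive in size $h$ form a subspace of dimension at most $2\,d!\,d^q/(q!)^2$.
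\end{lemma}
\begin{proof}
For $\pi\in\symgrp_d$ and $v_b=(j_b,\beta_b)$, $1\le b\le d$, put
\[
T_\pi(v_1,\dots,v_d)=\zeta_{j_{\pi(1)}\beta_1}\cdots\zeta_{j_{\pi(d)}\beta_d}.
\]
For $\sigma\in\symgrp_m$, let $\pi_\sigma$ be the $d$-cycle which sends each term of the cyclic sequence $(\sigma(1),\dots,\sigma(m),d)$ to the preceding term. These cycles are distinct. Multiplying the matrix units and reordering the Grassmann variables gives
\[
\tr\bigl(w\langle\Theta_{v_1},\dots,\Theta_{v_m}\rangle\,\Theta_{v_d}\bigr)=\sum_\sigma w_\sigma\,T_{\pi_\sigma}(v_1,\dots,v_d).
\]
Suppose that $w$ does not survive. Then $\sum w_\sigma T_{\pi_\sigma}=0$. Put $\widehat w=\sum w_\sigma\pi_\sigma\in\QQ[\symgrp_d]$; the map $w\mapsto\widehat w$ is injective.

Let $W=\QQ^h$. Extended linearly, $T_\pi$ is the map which applies $\pi$ to the first factor of $W^{\otimes d}\otimes W^{\otimes d}$ and then projects to the coinvariants
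\[
(W^{\otimes d}\otimes W^{\otimes d}\otimes\sgn)_{\symgrp_d}=\Lambda^d(W\otimes W).
\]
Let $V_\lambda$ be an irreducible representation of $\symgrp_d$ whose Young diagram fits in the $h\times h$ square. By Schur--Weyl duality, both $V_\lambda$ and $V_\lambda^*\otimes\sgn$ are direct summands of $W^{\otimes d}$. On their tensor product the projection is the duality pairing, with values in a line of $\Lambda^d(W\otimes W)$. Hence $\widehat w$ annihilates $V_\lambda$.

Thus $\widehat w$ lies in an ideal of dimension $\sum(\dim V_\lambda)^2$, the sum being over diagrams with at least $q$ rows or at least $q$ columns. By Schensted's theorem \cite{Sch}, this is the number of permutations of $d$ letters having a monotone subsequence of length $q$. That number is at most $2\binom dq d!/q!\le2\,d!\,d^q/(q!)^2$.
\end{proof}

\subsection{Surviving identities}
\begin{theorem}[existence of a surviving identity]\label{thm:identity}
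Let $s,t\ge0$ and $N=s+t\ge2$. There is an $(s|t)$-identity of degree $m=8(N+1)^2-1$ which survives in size $h=10N+9$.
\end{theorem}
\begin{proof}
It is enough to show that each of the bounds in Lemmas~\ref{lem:count-identities} and~\ref{lem:count-survival} is less than $(m-1)!/2$. We use $j!\ge(j/e)^j$. Since $m\ge8N(N+1)$ and $m\ge71$,
\[
\frac{(eN(N+1))^m}{(m-1)!}\le m\Bigl(\frac{e^2N(N+1)}m\Bigr)^m\le m\Bigl(\frac{e^2}8\Bigr)^m<\frac12.
\]
Next, $q=10(N+1)\ge30$ and $d=0.08\,q^2$, so
\[
\frac{2\,d!\,d^q}{(m-1)!\,(q!)^2}\le2d^2\Bigl(\frac{e^2d}{q^2}\Bigr)^q\le0.0128\,q^4\,(0.6)^q<\frac12.
\]
In both lines the last function decreases in the given range. Its initial value is less than $0.26$ in the first line and less than $0.003$ in the second.
\end{proof}

\section{Atiyah classes of direct images}\label{sec:atiyah}
Throughout this section, $X$ is a smooth connected complex quasi-projective variety. Sheaves and cohomology are taken in the analytic topology. We use without comment that analytification commutes with projective direct images.

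\begin{definition}
An \textit{lci cycle of codimension $c\ge0$} on $X$ is a projective morphism $f\colon Z\to X$, where $Z$ is a local complete intersection scheme of pure dimension $\dim X-c$. Its class is $f_*[Z]\in\CH^c(X)$. Its \textit{corank at $z$} is
\[
\dim\ker(T_zZ\to T_{f(z)}X)=\dim\bigl(\Omega_{Z/X}\otimes\CC(z)\bigr).
\]
We write $\Sigma^j(f)\subset Z$ for the closed set where the corank is at least $j$. We say that $f$ has \textit{corank at most $s$} if $\Sigma^{s+1}(f)$ is empty.
\end{definition}

Our aim is to show that the Atiyah class of $Rf_*\cO_Z$ then satisfies every $(s|s+c)$-identity. We first resolve $\cO_Z$ by a soft differential graded algebra with many generators. We then choose a connection on it for which only a few generators matter near each point.

\subsection{Preliminaries}\label{subsec:prelim}
We recall standard facts about Atiyah classes; see \cite{Ati,BF}. The sequence of first jets defines a morphism $\At_K\colon K\to K\otimes\Omega_X[1]$, natural in the object $K$ of the derived category of $\cO_X$-modules. Let $u=\sum u_\sigma\sx_{\sigma(1)}\cdots\sx_{\sigma(r)}$ be multilinear. Define
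\[
u(\At_K)\colon K\longrightarrow K\otimes\Omega_X^{\otimes r}[r]
\]
as the $r$-th iterate of $\At_K$ followed by $\sum\sgn(\sigma)u_\sigma\sigma$, where $\sigma$ moves the $j$-th tensor factor to position $\sigma(j)$. By naturality, the vanishing of $u(\At_K)$ passes to shifts and direct summands of $K$.

Suppose that $K$ is represented by a complex with differential $D$ whose terms carry connections $\nabla=\sum\nabla_i\otimes dx_i$, written in local coordinates $x_i$. Then $\At_K$ is represented up to sign by $[D,\nabla]$. Putting $\alpha_i=[D,\nabla_i]$, we see that $u(\At_K)$ is represented up to sign by
\begin{equation}\label{eq:representative}
\sum_{i_1,\dots,i_r}u\langle\alpha_{i_1},\dots,\alpha_{i_r}\rangle\otimes dx_{i_1}\otimes\dots\otimes dx_{i_r}.
\end{equation}
For a vector bundle $F$ with a connection compatible with the holomorphic structure, this applies to the Dolbeault complex. Up to sign, $\alpha_i$ is then the $\operatorname{End}(F)$-valued $(0,1)$-form $\Theta_i$ which is the coefficient of $dx_i$ in the $(1,1)$-part of the curvature.

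For an algebraic perfect complex $K$, put
\[
\tau_u(K)=\tr u(\At_K)\in H^r(X,\Omega_X^{\otimes r}).
\]
This defines a homomorphism on $K_0(X)$ which commutes with pullback. Indeed, represent $K$ by a bounded complex of vector bundles and choose a connection on each term. On the total Dolbeault complex the $\alpha_i$ are triangular, with the curvature components of the terms on the diagonal, and only the diagonal contributes to the supertrace.

\subsection{A soft Koszul resolution}
Fix an lci cycle $f\colon Z\to X$ of codimension $c$ and corank at most $s$, and put $t=s+c$. Embed $Z$ over $X$ in $Y=X\times\proj^M$, with $M>s$. Its ideal $I$ is locally generated by a regular sequence of length $b=M+c$.

We need partitions of unity which behave as constants under holomorphic differentiation. So let $P$ be a second copy of $Y$, regarded as a smooth manifold with variable $p$, and embed $Z$ diagonally in $P\times Y$. For a coherent sheaf $\cG$ on $Y$, consider the sheaf on $P\times Y$ associated with
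\[
P'\times U\longmapsto\{\text{smooth $q$-forms on $P'$ with values in the Fr\'echet space }\cG(U)\}.
\]
Let $\cC^q(\cG)$ be its restriction to $Z$, and put $\cC=\cC^\bullet(\cO_Y)$. A section of $\cC^0$ is a germ of a smooth function $g(p,x,y)$ which is holomorphic in $(x,y)\in X\times\proj^M$. The stalk $\cC^0_z$ is a local ring, whose residue map is evaluation at $(z,z)$. We use three properties.
\begin{enumerate}
\item The functor $\cG\mapsto\cC^q(\cG)$ is exact. Indeed, sections over a Stein open set are exact in $\cG$, and the completed tensor product with the nuclear space $C^\infty(P')$ preserves short exact sequences of Fr\'echet spaces \cite[Chapters~43, 44 and~50]{Tre}.
\item The complex $(\cC^\bullet(\cG),d_P)$ resolves $\cG|_Z$, by the Poincar\'e lemma in the variable $p$.
\item Every $\cC^0$-module is fine, hence acyclic for $f_*$.
\end{enumerate}

\begin{lemma}\label{lem:generators}
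There are a smooth complex vector bundle $V$ of rank $b$ on a neighborhood of $Z$ in $P$, and a $C^\infty_P$-linear map $\delta\colon V\to I\cC^0$, such that evaluation at $p=z$ induces an isomorphism $V_z\to I\otimes\CC(z)$ for every $z\in Z$.
\end{lemma}
\begin{proof}
Cover $Z$ by finitely many open sets $U_i\subset Y$ on which $I$ has generators $g_{i1},\dots,g_{ib}$, and take a subordinate partition of unity $\rho_i$. The sections $\rho_i(p)\,g_{ij}(x,y)$ of $I\cC^0$ define a map from a trivial bundle. It induces a continuous surjection onto the conormal bundle of $Z$. The orthogonal complement of the kernel is given by a continuous map from $Z$ to a Grassmannian. Extend this map to a neighborhood of $Z$ and approximate it by a smooth map. A close enough approximation defines a subbundle $V$ which is still complementary to the kernel along $Z$.
\end{proof}

Let $\cR=\cC\otimes_{C^\infty_P}\Lambda V$ be the graded commutative algebra freely generated over $\cC$ by $V$, placed in degree $-1$. It is bounded, and it carries a second grading by the form degree in $\cC$. Extend $\delta$ to a derivation of degree one which vanishes on $\cC$. Let $\varepsilon\colon\cR\to\cC^\bullet(\cO_Z)$ be the natural algebra map killing $V$.

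At a point $z$, the images under $\delta$ of a frame of $V$ differ from a regular sequence generating $I_z$ by an invertible matrix over $\cC^0_z$. By property (1) and the exactness of Koszul complexes, $\varepsilon$ is surjective and $(\ker\varepsilon,\delta)$ is acyclic. The next lemma is a variant of the twisted Koszul resolutions of Toledo and Tong \cite{TT}.

\begin{lemma}\label{lem:differential}
There is a derivation $D$ of $\cR$ of degree one such that
\[
D^2=0,\qquad D|_{\cC}=d_P,\qquad\varepsilon D=d_P\,\varepsilon,
\]
and $D-\delta$ raises the form degree. The complex of $\cO_X$-modules $(f_*\cR,D)$ represents $Rf_*\cO_Z$.
\end{lemma}
\begin{proof}
We construct derivations $D_q$ having all the stated properties except the first, and such that $D_q^2$ raises the form degree by at least $q$. For $D_1$, take the sum of $\delta$ and the covariant exterior derivative in $p$ of any connection on $V$.

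Given $D_q$, the derivation $D_q^2$ vanishes on $\cC$. Let $C$ be its component which raises the form degree by exactly $q$. From $[D_q,D_q^2]=0$ we get $[\delta,C]=0$. Hence $\delta C\eta=C\delta\eta=0$ for every section $\eta$ of $V$. Also $\varepsilon C\eta=0$, because $\varepsilon D_q^2=0$. By acyclicity we can solve $\delta B\eta=C\eta$ on a local frame, with $B\eta$ of degree zero and form degree $q$. A partition of unity in $p$ gives a global $C^\infty_P$-linear solution $B\colon V\to\cR^0$. Since $q\ge1$, the element $B\eta$ lies in the ideal generated by $V$, so $\varepsilon B\eta=0$. Extend $B$ to a derivation vanishing on $\cC$, and put $D_{q+1}=D_q-B$. The component of $D_{q+1}^2$ raising the form degree by $q$ is $C-[\delta,B]$, which is zero.

Take $D=D_q$ with $q>\dim_{\mathbf R}P$. Filtering by the form degree shows that $\varepsilon$ is a quasi-isomorphism from $(\cR,D)$ to $(\cC^\bullet(\cO_Z),d_P)$. All the maps are $f^{-1}\cO_X$-linear, so properties (2) and (3) give the last assertion.
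\end{proof}

\subsection{Adapted connections}
Choose local coordinates $x_i$ on $X$ and $y_j$ on $\proj^M$, and a local frame $\eta_1,\dots,\eta_b$ of $V$. Call a derivation of $\cR$ \textit{vertical} if it has the form
\[
\sum_{j=1}^Mg_j\frac{\partial}{\partial y_j}+\sum_{j=1}^bg'_j\frac{\partial}{\partial\eta_j},\qquad g_j,g_j'\in\cR.
\]
Changes of frame depend only on $p$, so this notion is independent of the choices. Vertical derivations are closed under brackets, and they kill functions of $x$ and forms in $p$.

By a \textit{connection} on $\cR$ we mean an operator $\nabla=\sum\nabla_i\otimes dx_i$ with
\[
\nabla_i=\frac{\partial}{\partial x_i}+\gamma_i,\qquad\gamma_i\text{ vertical of degree zero},
\]
where $\partial/\partial x_i$ kills $V$. Connections can be glued with partitions of unity in $p$, and they induce connections on the terms of $f_*\cR$. In a local frame, $D$ is the sum of $d_P$ and a vertical derivation. The operators $d_P$ and $\partial/\partial x_i$ commute, and their brackets with vertical derivations are vertical. It follows that $\alpha_i=[D,\nabla_i]$ is vertical.

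Define a smooth bundle map $\lambda\colon V\to T^*\proj^M$ on a neighborhood of $Z$ in $P$ by
\[
\lambda_p(\eta)=d_y\bigl((\delta\eta)(p,\cdot\,)\bigr)\big|_{(x,y)=p}.
\]
At $z\in Z$ this is the conormal map, with cokernel $\Omega_{Z/X}\otimes\CC(z)$. Since $b=M+c$, we get
\begin{equation}\label{eq:kernel}
\dim\ker\lambda_z\le s+c=t.
\end{equation}

\begin{definition}
Let $H\subset V$ be a smooth subbundle over an open set, such that $\lambda|_H$ is injective on every fiber. A connection is \textit{adapted to $H$} if $\nabla\eta=0$ and $\nabla D\eta=0$ for all smooth sections $\eta$ of $H$.
\end{definition}

It suffices to check this on a frame of $H$, because $\nabla$ kills forms in $p$.

\begin{lemma}\label{lem:adapted}
Let $H$ be as in the definition.
\begin{enumerate}
\item There is a connection adapted to $H$.
\item If $\nabla$ is adapted to $H$ and $H$ has rank at least $M-s$ at $z$, then there is an $(s|t)$-system $(\nu_j)$ on $\cR_z$ such that every $\alpha_i$ lies in $\sum_j\cR_z\nu_j$.
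\end{enumerate}
\end{lemma}
\begin{proof}
Choose the frame near $z$ so that $\eta_1,\dots,\eta_a$ span $H$. The ring $\cR^0_z$ is a nilpotent extension of $\cC^0_z$, hence local. The matrix $\bigl(\partial(D\eta_i)/\partial y_j\bigr)_{i\le a,\,j\le M}$ reduces to that of $\lambda_z|_H$ modulo the maximal ideal. After renumbering the $y_j$, its first $a$ columns therefore form an invertible matrix. Consequently a vertical derivation of $\cR_z$ is determined by its values on the elements
\begin{equation}\label{eq:coordinates}
D\eta_1,\dots,D\eta_a,\quad y_{a+1},\dots,y_M,\quad\eta_1,\dots,\eta_b,
\end{equation}
and these values can be prescribed arbitrarily.

For (1), let $\gamma_i$ take the value $-\partial(D\eta_j)/\partial x_i$ on $D\eta_j$ for $j\le a$, and zero on the other elements of \eqref{eq:coordinates}. This gives adapted connections locally. Gluing by a partition of unity preserves the property.

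For (2), take $j\le a$. We have
\[
\alpha_i\eta_j=D\nabla_i\eta_j-\nabla_iD\eta_j=0,\qquad\alpha_iD\eta_j=D\nabla_iD\eta_j-\nabla_iD^2\eta_j=0.
\]
Consider the basis of vertical derivations dual to \eqref{eq:coordinates}, and let the $\nu_j$ be its members dual to $y_{a+1},\dots,y_M$ and $\eta_{a+1},\dots,\eta_b$. Each $\alpha_i$ is an $\cR_z$-linear combination of the $\nu_j$. Their brackets are vertical and vanish on \eqref{eq:coordinates}, so they are zero. Among the $\nu_j$, there are $M-a\le s$ even ones and $b-a\le t$ odd ones.
\end{proof}

A subbundle $H$ of rank $M-s$ need not exist globally. However, local ones can be chosen to be nested, and this is enough.

\begin{lemma}[gluing]\label{lem:gluing}
There is a connection on $\cR$ which, near each point of $Z$, is adapted to a subbundle of rank at least $M-s$.
\end{lemma}
\begin{proof}
Choose Hermitian metrics on $V$ and $T^*\proj^M$. By \eqref{eq:kernel}, the $(t+1)$-st smallest eigenvalue of $\lambda^*\lambda$ is positive along $Z$. After shrinking the neighborhood and rescaling the metric on $V$ by a function, we may assume that this eigenvalue exceeds $1$ everywhere.

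Fix numbers $0<\mu_0<\dots<\mu_t<1$, and let $U_j$ be the open set where $\mu_j$ is not an eigenvalue. At most $t$ eigenvalues are less than $1$, so the $t+1$ sets $U_j$ form a cover. Over $U_j$, let $H_j$ be the sum of the eigenspaces with eigenvalue greater than $\mu_j$. It is a smooth subbundle, of locally constant rank at least $b-t=M-s$, on which $\lambda$ is injective. For $i\le j$ we have $H_j\subset H_i$ over $U_i\cap U_j$.

Choose a connection $\nabla^{(j)}$ over $U_j$ adapted to $H_j$, and a partition of unity $\rho_j$ subordinate to the cover. Put $\nabla=\sum\rho_j\nabla^{(j)}$. Given $z$, let $j$ be the largest index such that $z$ lies in the support of $\rho_j$. Every $\nabla^{(i)}$ which contributes near $z$ has $i\le j$, so it is adapted to $H_j$ there. Hence so is $\nabla$.
\end{proof}

\subsection{Bounded corank implies polynomial identities}
\begin{theorem}\label{thm:PI}
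Let $f\colon Z\to X$ be an lci cycle of codimension $c$ and corank at most $s$. Then $w(\At_{Rf_*\cO_Z})=0$ for every $(s|s+c)$-identity $w$.
\end{theorem}
\begin{proof}
Represent $Rf_*\cO_Z$ by $f_*\cR$, with the connection of Lemma~\ref{lem:gluing}. By Lemma~\ref{lem:adapted}(2), each operator $w\langle\alpha_{i_1},\dots,\alpha_{i_m}\rangle$ vanishes on every stalk of $\cR$. So the representative \eqref{eq:representative} is zero.
\end{proof}

For smooth morphisms a simpler argument applies to all relative forms. This variant is used only in Section~\ref{sec:families}.

\begin{proposition}\label{prop:smooth}
Let $f\colon Z\to X$ be smooth and projective of relative dimension at most $s$. Then $w(\At_{Rf_*\Omega^j_{Z/X}})=0$ for every $(s|0)$-identity $w$ and every $j$.
\end{proposition}
\begin{proof}
Let $\cA_0$ be the algebra of smooth $(0,\bullet)$-forms on $Z$, and put $\cA=\cA_0\otimes\Omega^\bullet_{Z/X}$. This algebra has anticommuting differentials $\dbar$ and $\partial_{Z/X}$, and it is locally generated by $\cA_0$ and $\partial_{Z/X}\cA_0$. Take local coordinates $(x,y)$ with $f(x,y)=x$. A derivation
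\[
\xi=\sum v_i\frac\partial{\partial x_i}+\sum g_j\frac\partial{\partial y_j},\qquad v_i\in f^{-1}\cO_X,\quad g_j\in\cA_0,
\]
of $\cA_0$ extends uniquely to a derivation $L_\xi$ of $\cA$ with $[L_\xi,\partial_{Z/X}]=0$, the Lie derivative. It preserves each $\cA_0\otimes\Omega^j_{Z/X}$. By uniqueness, $\xi\mapsto L_\xi$ is $f^{-1}\cO_X$-linear, preserves brackets, and satisfies $[\dbar,L_\xi]=L_{[\dbar,\xi]}$.

Choose a smooth splitting of $T_Z\to f^*T_X$, and let $\xi_i$ be the lift of $\partial/\partial x_i$. Then $\nabla_i=L_{\xi_i}$ defines a connection on the direct image of the Dolbeault complex of $\Omega^j_{Z/X}$. We have $\alpha_i=L_{\kappa_i}$, where $\kappa_i=[\dbar,\xi_i]$ lies in $\sum\cA_0\,\partial/\partial y_j$. Therefore
\[
w\langle\alpha_{i_1},\dots,\alpha_{i_m}\rangle=L_{w\langle\kappa_{i_1},\dots,\kappa_{i_m}\rangle}=0.\qedhere
\]
\end{proof}

\section{Corank obstructions}\label{sec:obstructions}
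We now turn Theorem~\ref{thm:PI} into a linear condition on cycle classes, and then evaluate that condition on Grassmannians. Fix $c\ge2$ and $s\ge0$. Let $w$ be the $(s|s+c)$-identity given by Theorem~\ref{thm:identity}. It has degree $m$ and survives in size $h$, where
\[
m=8(2s+c+1)^2-1,\qquad h=20s+10c+9.
\]
Put $r=m+c-1$ and $u=w(\sx_1,\dots,\sx_m)\,\sx_{m+1}\cdots\sx_r$. Thus $u$ is a product of exactly $c$ Lie polynomials.

\subsection{The operation}
For a smooth quasi-projective variety $X$, the Chern character is an isomorphism $K_0(X)_\QQ\simeq\CH^*(X)_\QQ$. Define
\[
\ob_{s,c}=\tau_u\circ\ch^{-1}\colon\CH^*(X)_\QQ\longrightarrow H^r(X,\Omega_X^{\otimes r}).
\]
This map is $\QQ$-linear and commutes with pullback.

Let $\Phi$ be a homogeneous invariant polynomial on $\gl_k$ with rational coefficients, and let $\widetilde\Phi$ be its polarization. For a vector bundle $F$ of rank $k$, write $\Phi(F)\in\CH^*(X)_\QQ$ for the value of $\Phi$ on the Chern roots of $F$.

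\begin{lemma}\label{lem:chern-weil}
If $\deg\Phi>c$, then $\ob_{s,c}(\Phi(F))=0$. If $\deg\Phi=c$, then $\ob_{s,c}(\Phi(F))$ is represented, up to a nonzero constant, by the $\Omega_X^{\otimes r}$-valued $(0,r)$-form with components
\begin{equation}\label{eq:form}
\widetilde\Phi\bigl(w\langle\Theta_{i_1},\dots,\Theta_{i_m}\rangle,\Theta_{i_{m+1}},\dots,\Theta_{i_r}\bigr),
\end{equation}
where the $\Theta_i$ are the curvature components of a Hermitian metric on $F$. In particular, $\ob_{s,c}$ vanishes on $\CH^j(X)_\QQ$ for $j>c$.
\end{lemma}
\begin{proof}
Let $j=\deg\Phi\ge c$. Symmetric polynomials in $e^{z_1}-1,\dots,e^{z_k}-1$ are dense among symmetric power series in $z_1,\dots,z_k$. So there is a rational virtual character $\chi$ of $\GL_k$ such that $\chi(e^A)-\Phi(A)$ vanishes at $A=0$ to order greater than $\max(j,\dim X)$. The associated virtual bundle $\chi(F)$ has Chern character $\Phi(F)$.

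View $\chi$ as a linear form on the enveloping algebra $U(\gl_k)$, so that $\chi(e^A)=\sum\chi(A^d)/d!$. The powers $A^{d'}$ with $d'\le d$ span the $d$-th step of the standard filtration of $U(\gl_k)$. Hence $\chi$ vanishes on products of fewer than $j$ elements of $\gl_k$, and
\[
\chi(A_1\cdots A_j)=j!\,\widetilde\Phi(A_1,\dots,A_j).
\]
By Section~\ref{subsec:prelim}, the class $\tau_u(\chi(F))$ is represented up to sign by the form with components $\chi(u\langle\Theta_{i_1},\dots,\Theta_{i_r}\rangle)$, the products being taken in $U(\gl_k)$. Now
\[
u\langle\Theta_{i_1},\dots,\Theta_{i_r}\rangle=w\langle\Theta_{i_1},\dots,\Theta_{i_m}\rangle\,\Theta_{i_{m+1}}\cdots\Theta_{i_r},
\]
and this is a product of $c$ forms with values in $\gl_k$, because $w$ is a Lie polynomial. The first two assertions follow. The last one holds because the classes $\ch_j(F)$ span $\CH^j(X)_\QQ$.
\end{proof}

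\begin{theorem}[vanishing of the obstruction]\label{thm:obstruction}
Let $f\colon Z\to X$ be an lci cycle of codimension $c$. If $f$ has corank at most $s$, then $\ob_{s,c}(f_*[Z])=0$. The same holds if $f(\Sigma^{s+1}(f))$ has codimension greater than $r$ in $X$.
\end{theorem}
\begin{proof}
Assume first that $f$ has corank at most $s$, and let $K=Rf_*\cO_Z$. The morphism $u(\At_K)$ is the $(c-1)$-st iterate of $\At_K$ followed by $w(\At_K)\otimes1$. It vanishes by Theorem~\ref{thm:PI}, so $\ob_{s,c}(\ch K)=\tau_u(K)=0$. By Riemann--Roch \cite[Theorem~18.3]{Ful}, $\ch K$ is the sum of $f_*[Z]$ and of classes of codimension greater than $c$. Lemma~\ref{lem:chern-weil} shows that the latter do not contribute.

For the second assertion, apply the first over the complement of $f(\Sigma^{s+1}(f))$. Restriction to the complement of an analytic subset of codimension greater than $r$ is injective on $H^r$ of a vector bundle \cite{Scheja}.
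\end{proof}

\subsection{Grassmannians}
Let $G=\Gr(k,k+\ell)$ be the Grassmannian of $k$-planes in $\CC^{k+\ell}$, with tautological subbundle $S$ and hyperplane class $\sigma_1=-c_1(S)$. Every class in $\CH^c(G)_\QQ=H^{2c}(G,\QQ)$ has the form $\Phi(S)$. When $c\le\min(k,\ell)$, the dimension of this group is the number of partitions of $c$, which is at least two.

\begin{proposition}\label{prop:kernel}
If $\min(k,\ell)\ge20s+11c+8$, then the kernel of $\ob_{s,c}$ on $\CH^c(G)_\QQ$ is $\QQ\cdot\sigma_1^c$.
\end{proposition}
\begin{proof}
The values of $w$ have trace zero. So \eqref{eq:form} vanishes for $\Phi=\tr^c$, and $\sigma_1^c$ lies in the kernel.

Conversely, suppose that $\ob_{s,c}(\Phi(S))=0$. Give $S$ its standard metric. The form \eqref{eq:form} is invariant under $\mathrm U(k+\ell)$. As $G$ is a compact Hermitian symmetric space, it is parallel and hence $\dbar$-harmonic. Being exact, it vanishes identically.

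In the chart of graphs of $\ell\times k$ matrices $z$, the metric on $S$ is $1+z^*z$, and its curvature at the origin is $dz^*\wedge dz$. Up to sign, the coefficient of $dz_{\beta j}$ is the matrix $\Theta_{(j,\beta)}$ of \eqref{eq:theta}, with $\zeta_{i\beta}=d\bar z_{\beta i}$.

The hypothesis says that $k,\ell\ge h+c-1$. Since $w$ survives in size $h$, we can choose $v_1,\dots,v_m\in\{1,\dots,h\}^2$ such that
\[
w\langle\Theta_{v_1},\dots,\Theta_{v_m}\rangle=\sum_\mu A_\mu\,\mu\ne0.
\]
Here $\mu$ runs over the monomials in the $\zeta_{i\beta}$ with $\beta\le h$, and the matrices $A_\mu$ have trace zero. In the other $c-1$ arguments of \eqref{eq:form}, use $\Theta_{(j_1,h+1)},\dots,\Theta_{(j_{c-1},h+c-1)}$. The coefficient of $\mu\,\zeta_{i_1,h+1}\cdots\zeta_{i_{c-1},h+c-1}$ then gives
\[
\widetilde\Phi(A_\mu,E_{i_1j_1},\dots,E_{i_{c-1}j_{c-1}})=0
\]
for all values of the indices. The subspace of matrices $A$ with $\widetilde\Phi(A,\cdot\,,\dots,\cdot\,)=0$ is stable under conjugation, and it contains a nonzero matrix of trace zero. It therefore contains $\mathfrak{sl}_k$. By symmetry $\widetilde\Phi$ factors through the trace in every argument, so $\Phi$ is a multiple of $\tr^c$.
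\end{proof}

\begin{theorem}\label{thm:main}
Let $c\ge2$, $s\ge0$ and $\min(k,\ell)\ge20s+11c+8$. Let $f\colon Z\to\Gr(k,k+\ell)$ be an lci cycle of codimension $c$ whose class is not a rational multiple of $\sigma_1^c$. Then $f$ has corank greater than $s$ at some point. More precisely, $f(\Sigma^{s+1}(f))$ is nonempty of codimension at most $8(2s+c+1)^2+c-2$.
\end{theorem}
\begin{proof}
Combine Theorem~\ref{thm:obstruction} and Proposition~\ref{prop:kernel}.
\end{proof}

Koll\'ar and Voisin proved that every cycle is a flat pushforward of products of divisors from a smooth projective variety \cite{KV}. The second part of the next corollary bounds from below the embedding dimension of the fibers in any such presentation.

\begin{corollary}
Under the numerical hypotheses of Theorem~\ref{thm:main}, let $\gamma\in H^{2c}(G,\QQ)$ lie outside $\QQ\cdot\sigma_1^c$; any Schubert class of codimension $c$ is an example.
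\begin{enumerate}
\item The class $\gamma$ is not a rational combination of classes of subvarieties which admit an alteration, with smooth source, of corank at most $s$.
\item The class $\gamma$ is not a rational combination of classes $g_*(D_1\cdots D_j)$, where $g\colon W\to G$ has corank at most $s$, $W$ is smooth projective, and the $D_i$ are divisors on $W$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Pieri's formula, $\sigma_1^c$ involves all the Schubert classes of codimension $c$, so it is proportional to none of them. An alteration of a subvariety realizes a positive multiple of its class, which gives (1). For (2), we may assume that the $D_i$ are very ample. By Bertini's theorem, their product is the class of a smooth subvariety $Z\subset W$, and $g|_Z$ has corank at most $s$.
\end{proof}

\subsection{The optimal corank}
The upper bound uses degeneracy loci, as in Kleiman's work \cite{Kle}.

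\begin{lemma}\label{lem:upper}
Let $X$ be a smooth projective $n$-fold and $1\le c\le n$. Then $\CH^c(X)_\QQ$ is spanned by classes $f_*[Z]$ with $Z$ smooth projective, such that the corank $j$ of $f$ at any point satisfies $(j+1)(j+c)\le n$.
\end{lemma}
\begin{proof}
For a vector bundle $F$, the class $\ch_c(F(d))$ is polynomial in $d$. So $\CH^c(X)_\QQ$ is spanned by the classes $\ch_c(F)$ with $F$ globally generated. The class $c_c(F^{\oplus d})$ is polynomial in $d$, with linear coefficient $\pm(c-1)!\,\ch_c(F)$. It therefore suffices to realize $c_c(F)$ for $F$ globally generated of rank $a\ge c$.

Let $\varphi\colon\cO_X^{\,a-c+1}\to F$ be general. It defines a general section of the globally generated bundle $F\boxtimes\cO(1)$ on $X\times\proj^{a-c}$. The zero scheme $Z$ is empty or smooth of dimension $n-c$. For the projection $f\colon Z\to X$, the class $f_*[Z]$ is the pushforward of $c_a(F\boxtimes\cO(1))$, which is $c_c(F)$. The scheme-theoretic fiber of $f$ over $x$ is the linear space $\proj(\ker\varphi_x)$, so the corank along it is $\dim\ker\varphi_x-1$. For general $\varphi$, the locus where $\dim\ker\varphi_x\ge j+1$ is empty or has codimension $(j+1)(j+c)$.
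\end{proof}

\begin{theorem}\label{thm:order}
For $2\le c\le n$,
\[
\frac{\sqrt n-11c-8}{20}<s(n,c)<\sqrt n.
\]
The same bounds hold if, in the definition of $s(n,c)$, one allows all lci cycles, or works modulo homological equivalence, or both.
\end{theorem}
\begin{proof}
The upper bound follows from Lemma~\ref{lem:upper}. For the lower bound, put $k=\lfloor\sqrt n\rfloor$ and $X=\Gr(k,2k)\times\proj^{n-k^2}$. Rational and homological equivalence agree on $X$. Suppose that lci cycles of corank at most $s$ span $\CH^c(X)_\QQ$. Then $\ob_{s,c}$ vanishes on this group by Theorem~\ref{thm:obstruction}. Since $\Gr(k,2k)$ is a retract of $X$, the operation also vanishes on $\CH^c(\Gr(k,2k))_\QQ$. Proposition~\ref{prop:kernel} forces
\[
20s+11c+8\ge k+1>\sqrt n.\qedhere
\]
\end{proof}

\section{Families over locally symmetric varieties}\label{sec:families}
The curvature computation for Grassmannians applies equally to their noncompact duals. Let $\mathsf G=\SU(k,\ell)$ and $\mathsf K=\mathrm S(\mathrm U(k)\times\mathrm U(\ell))$. For a torsion-free cocompact lattice $\Gamma\subset\mathsf G$, the quotient $X=\Gamma\backslash\mathsf G/\mathsf K$ is a smooth projective variety.

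We use three known results.
\begin{enumerate}
\item Let $f\colon Z\to X$ be smooth and projective. By hard Lefschetz and Deligne's criterion \cite[Th\'eor\`eme~1.5]{Del}, the complex $\bigoplus_jRf_*\Omega^j_{Z/X}[-j]$ is isomorphic to $\bigoplus_i\cH^i[-i]$, where $\cH^i=\bigoplus_jR^{i-j}f_*\Omega^j_{Z/X}$.
\item A harmonic metric on a semisimple local system determines a Higgs bundle, which up to isomorphism depends only on the local system. For $R^if_*\CC$, its underlying holomorphic bundle is $\cH^i$ \cite[Sections~1 and~4]{Sim}.
\item Suppose that $\min(k,\ell)\ge2$. By Margulis superrigidity \cite{Mar}, \cite[Corollary~16.1.4]{WM}, a finite-dimensional complex representation of $\Gamma$ agrees on a subgroup of finite index with a product $\rho_1\rho_2$. Here $\rho_1$ is a continuous representation of $\mathsf G$, and $\rho_2$ has relatively compact image commuting with $\rho_1(\mathsf G)$.
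\end{enumerate}

\begin{theorem}\label{thm:families}
Let $s\ge2$ and $\min(k,\ell)\ge10s+9$. For every smooth projective morphism $f\colon Z\to X$ of relative dimension at most $s$, all the local systems $R^if_*\QQ$ have finite monodromy.
\end{theorem}
\begin{proof}
After a finite \'etale base change, the monodromy of $R^if_*\CC$ is $\rho_1\rho_2$ as in (3). By Theorem~\ref{thm:identity} there is an $(s|0)$-identity $w$ which survives in size $10s+9$. Proposition~\ref{prop:smooth} and (1) give $w(\At_{\cH^i})=0$.

Let $E$ be the space of the representation. Extend $d\rho_1$ linearly to $\mathfrak{sl}_{k+\ell}(\CC)$, and choose a Hermitian form on $E$ invariant under $\mathfrak{su}(k+\ell)$ and $\rho_2(\Gamma)$. The flat bundle is $\Gamma\backslash(\mathsf G\times_{\mathsf K}E)$, where $\mathsf K$ acts on $E$ by $\rho_1$ and $\Gamma$ acts on $E$ by $\rho_2$. Its flat connection is the sum of the canonical unitary connection and a parallel self-adjoint $1$-form. The metric is therefore harmonic; compare \cite{Zuc}. By (2), $\cH^i$ is isomorphic to this bundle with the holomorphic structure of the canonical connection.

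The curvature of that connection is $d\rho_1(\Psi)$, where $\Psi$ is the curvature of the principal bundle $\mathsf G\to\mathsf G/\mathsf K$. So $w(\At_{\cH^i})$ is represented by the parallel form with components $d\rho_1(w\langle\Psi_{v_1},\dots,\Psi_{v_m}\rangle)$. This form is harmonic and exact, hence zero.

The $\gl_k$-component of $\Psi$ is the curvature of the tautological bundle, whose metric is now $1-z^*z$. At the origin its components are again the matrices \eqref{eq:theta}, up to a common sign. Since $w$ survives, some $w\langle\Psi_{v_1},\dots,\Psi_{v_m}\rangle$ is nonzero. Thus $d\rho_1$ has a nonzero kernel in the simple Lie algebra $\mathfrak{sl}_{k+\ell}(\CC)$, and $\rho_1$ is trivial. The monodromy group is then relatively compact and preserves the integral lattice, so it is finite.
\end{proof}

\begin{remark}
The hypothesis cannot be replaced by one which is sublinear in $s$. Take a Hermitian form of rank $2k$ over a quartic CM field, with signatures $(k,k)$ and $(2k,0)$. The associated Shimura varieties are compact, and at sufficiently deep level their components have the form $X$ above with $\ell=k$. They carry abelian schemes of relative dimension $4k$ with infinite monodromy.
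\end{remark}

\end{document}
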